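# Gaussian Fluctuations for Random Transportation Problems with Heterogeneous Costs and Margins

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the minimum cost of a large transportation problem whose unit costs are independent random variables. Supplies and demands are arbitrary real numbers of comparable size, and every route may have its own cost distribution. We prove that the standardized minimum cost is asymptotically normal, with an error that decays as a power of the problem size. The result holds for every power-law behavior of the cost densities at zero. It also holds uniformly over a range of entropic penalties that includes the unpenalized linear program. The proof shows that a small entropic penalty shifts the optimal value by an amount with a large mean but a negligible variance. This rests on a stability theorem: all nearly optimal plans are close to one another, at a polynomial rate. For the classical random assignment problem, we obtain a rate of convergence to the normal limit.

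**Keywords:** transportation problem; random assignment; central limit theorem; entropic regularization; essential uniqueness

**JEL Classification:** C46, C61

## 1 Introduction

The transportation problem is a basic model of allocation. A planner moves a good from $m$ sources to $n$ destinations, meets given supplies and demands, and minimizes the total cost. When the unit costs are random, so is the minimum, and probability statements about it require its distribution. The existing distribution theory for independent costs concentrates on one case, the assignment problem with identically distributed costs. There, all supplies and demands equal one, and all routes are statistically alike. Most allocation problems have neither property. They display *margin heterogeneity*, since sources and destinations differ in size, and *cost heterogeneity*, since some routes are more likely to be cheap than others.

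Consider, for instance, a labor market in which worker $i$ supplies $a_i$ hours and firm $j$ demands $b_j$ hours. The hourly cost of mismatch is exponential, with a rate $\lambda_{ij}$ that depends on the skills and locations of both parties. The optimal allocation generally splits workers across firms, so it is supported on a spanning tree rather than on a matching. The cost array is not exchangeable either. The exact formulas for the homogeneous assignment problem then do not apply.

In this paper, we prove a central limit theorem that allows for both kinds of heterogeneity. The margins need only be comparable to one another, and so do the cost densities near zero. Neither has to converge to a limiting profile. The theorem comes with a polynomial bound in Wasserstein distance.

*Literature Review.* Mézard and Parisi (1985) predicted that the random assignment cost converges to $\zeta(2)$. Aldous (2001) proved this and also established *asymptotic essential uniqueness*: an almost optimal assignment agrees with the optimal one on almost all edges. For exponential costs, Linusson and Wästlund (2004) and Nair, Prabhakar, and Sharma (2005) obtained the exact mean, and Wästlund (2005) the exact variance. Wästlund (2012) and Larsson (2021) identified the first-order limit when the cost density behaves like $x^{d-1}$ at zero. For general linear programs with random costs, including transportation problems, Dyer, Frieze, and McDiarmid (1986) bounded the expected optimum.

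On fluctuations, Talagrand (1995) gave concentration bounds, and Chatterjee (2019) gave lower bounds of the correct order for a class of i.i.d. costs. Asymptotic normality remained a well-known open problem for many years. A separate literature treats a fixed cost function with sampled margins (del Barrio and Loubes, 2019), or random tables conditioned on their margins (Duan, Lyu, and Powell, 2026). In those models the randomness does not enter through the objective of a linear program.

Two studies are closest to ours. Cao (2021) proves a central limit theorem for diluted matching, in which a vertex may stay unmatched at a fixed penalty. A preprint by Mordant (2026) obtains the normal limit for the assignment problem with i.i.d. uniform costs. We use nothing from that work and claim no priority for the limit law in that case. We are not aware of an earlier central limit theorem for the transportation problem with general margins or with non-identical cost distributions, or of a polynomial rate for the assignment problem.

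*This paper.* We add an entropic penalty to the objective and profile out the row and column multipliers. The resulting value is smooth in the costs and has an explicit Hessian, so a second-order Poincaré inequality shows that it is nearly normal. The penalty needed for this step may move the value by more than its standard deviation. We show that the shift is almost deterministic, so that centering removes it.

The main work is a polynomial form of essential uniqueness. If a nearly optimal plan were far from the optimum, the optimal spanning tree would contain many long paths along which mass can be moved. These paths can be closed into cycles by routes that are almost free. The planner could then gain a large amount from a small independent perturbation of the costs. An elementary averaging bound rules out such a gain.

Section 2 introduces the model and the obstacle to a direct argument. Section 3 describes our approach and states the main theorem, and Section 4 lists what remains open. The appendix contains the secondary results, a comparison with earlier methods, and all proofs.

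*Notation.* An edge is a pair $e=(i,j)$ of a row and a column. For $m\times n$ arrays we write $\langle c,Z\rangle=\sum_e c_eZ_e$ and $\|Z\|_1=\sum_e|Z_e|$. For a set of rows $I$, $a(I)=\sum_{i\in I}a_i$, and $b(J)$ is defined likewise for columns. The Wasserstein distance $d_W(X,Y)$ is the supremum of $|\mathbb Eg(X)-\mathbb Eg(Y)|$ over 1-Lipschitz functions $g$. The standard normal distribution function and density are $\Phi$ and $\varphi$.

## 2 Fluctuations in Random Transportation Models

### 2.1 Model and Optimal Cost

Let $a_1,\dots,a_m$ and $b_1,\dots,b_n$ be positive numbers with a common total $S$, and put $N:=m+n$. The set of feasible plans is
$$
\mathcal P:=\Big\{Z\in[0,\infty)^{m\times n}:\ \sum_jZ_{ij}=a_i,\ \sum_iZ_{ij}=b_j\Big\}.
$$
The unit costs $\xi_{ij}$ are independent, with densities of order $x^{d-1}$ near zero. The number $d>0$ is called the pseudo-dimension. Uniform and exponential costs have $d=1$. We rescale the costs as $c_{ij}:=n^{1/d}\xi_{ij}$, so that the cheapest routes in a row have cost of order one. For a temperature $\tau\ge0$, define
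$$
V_\tau(c):=\min_{Z\in\mathcal P}\Big\{\langle c,Z\rangle+\tau\sum_eZ_e\log Z_e\Big\}. \tag{2.1}
$$
The minimum transportation cost in the original units is $n^{-1/d}V_0$. When $m=n$ and all margins equal one, this is the random assignment cost.

The minimizers are described by row and column *potentials* $(u,v)$, by which we mean an optimal solution of the dual problem. For $\tau=0$, they satisfy $u_i+v_j\le c_{ij}$, with equality wherever an optimal plan is positive. For $\tau>0$, the minimizer is $Z_{ij}=\exp\{(u_i+v_j-c_{ij})/\tau\}$, and
$$
V_\tau(c)=\max_{u,v}\Big\{\sum_ia_iu_i+\sum_jb_jv_j+\tau S-\tau\sum_{i,j}e^{(u_i+v_j-c_{ij})/\tau}\Big\}. \tag{2.2}
$$

### 2.2 The Smoothing Problem

The function $V_0$ is piecewise linear, and changing one cost can alter the optimal plan along a long cycle. For $\tau>0$, in contrast, the implicit function theorem shows that $V_\tau$ is smooth, and its gradient is the optimal plan $Z$.

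To find the Hessian, let $\Lambda:=\operatorname{diag}(Z_e)$. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of the arrays $\Lambda^{1/2}(u_i+v_j)_{ij}$, $(u,v)\in\mathbb R^{N}$. Differentiating the formula for $Z$ in a direction $\dot c$ gives
$$
\tau\Lambda^{-1/2}\dot Z=\Lambda^{1/2}(\dot u_i+\dot v_j-\dot c_{ij})_{ij}.
$$
Since $\dot Z$ has zero margins, the left side lies in the range of $\Pi$. Therefore
$$
\nabla^2V_\tau=-\tau^{-1}\Lambda^{1/2}\Pi\Lambda^{1/2},\qquad\|\nabla^2V_\tau\|_{\rm op}\le\tau^{-1}\max_eZ_e. \tag{2.3}
$$

Up to logarithms, the standard deviation of $V_\tau$ is $\sqrt n$, and (2.3) leads to a normal approximation with error $1/(\tau\sqrt n)$. This is useful only for $\tau\gg n^{-1/2}$. The deterministic bound on $|V_\tau-V_0|$ is of order $\tau n\log n$, which is negligible only for $\tau\ll n^{-1/2}$. The two ranges do not meet.

No argument valid for all linear programs can close this gap. If the feasible set is a segment between two vectors with disjoint supports, the optimum is the smaller of two independent sums, and its limit need not be normal. We must exclude such competition between distant plans.

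## 3 Regularization and Asymptotic Theory

We do not try to make $V_\tau-V_0$ small. Only its variance matters after centering, and the Poincaré inequality bounds that variance by the expected distance between the two optimal plans. Both plans are nearly optimal for the linear program. The relevant quantity is therefore
$$
D(\varepsilon):=\max\big\{\|Z-Z'\|_1:\ Z,Z'\in\mathcal P,\ \ \langle c,Z\rangle,\langle c,Z'\rangle\le V_0(c)+\varepsilon n\big\}. \tag{3.1}
$$
Theorem 2 in Appendix A shows that $\mathbb ED(\varepsilon)$ is at most $n\varepsilon^{\gamma}$, up to logarithms, where
$$
\gamma:=\frac{d_-}{2+4(1+1/d)(1+d_+)},\qquad d_-:=\min\{d,1\},\quad d_+:=\max\{d,1\}. \tag{3.2}
$$
We have $\gamma\le1/18$, with equality at $d=1$. Our conditions and main result are as follows.

**Assumption 1.** There are constants $d>0$ and $B\ge1$ such that:

*(i)* All $a_i$ and $b_j$ lie in $[1/B,B]$, and $\sum_ia_i=\sum_jb_j$.

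*(ii)* The costs $\xi_{ij}$ are independent and positive, and $\mathbb E\xi_{ij}^4\le B$.

*(iii)* On $(0,1/B]$, the law of $\xi_{ij}$ has a continuously differentiable density $f_{ij}$ with
$$
B^{-1}x^{d-1}\le f_{ij}(x)\le Bx^{d-1},\qquad|f_{ij}'(x)|\le Bx^{d-2}.
$$

**Theorem 1.** *Under Assumption 1, there is a constant $C$, depending only on $B$ and $d$, such that for all $n\ge C$ and all $\tau\in[0,1]$, the variance $\sigma_\tau^2:=\operatorname{Var}V_\tau$ satisfies*
$$
n(\log n)^{-C}\le\sigma_\tau^2\le n(\log n)^C,
$$
*and*
$$
d_W\Big(\frac{V_\tau-\mathbb EV_\tau}{\sigma_\tau},\ \mathcal N(0,1)\Big)\le(\log n)^C\,n^{-\gamma/5}.
$$

Taking $\tau=0$, the standardized minimum transportation cost converges to $\mathcal N(0,1)$ along every sequence of problems that satisfy Assumption 1 with fixed $B$ and $d$.

**Remark 1 (row and column effects).** Adding deterministic terms $\alpha_i+\beta_j$ to the costs changes $V_\tau$ by a constant. Theorem 1 therefore allows additive row and column effects of any size.

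## 4 Final Remarks

We have shown that the optimal cost of a heterogeneous random transportation problem has Gaussian fluctuations, at a polynomial rate and uniformly down to zero temperature.

Three questions remain. First, the theorem standardizes by the exact mean and variance. It gives no formula for them, and it determines the order of the variance only up to logarithms. Second, the exponents are not optimized. For matching, the calculations of Aldous and Percus (2003) suggest that $D(\varepsilon)/n$ is of order $\varepsilon^{1/3}$. Third, our proof needs every route to have a comparable chance of being cheap. It does not cover a prescribed pattern of forbidden routes.

## Appendix

### A Technical Details

**Discussion of Assumption 1.** Part (i) implies that $m$ and $n$ are of the same order. It imposes no integrality or non-degeneracy condition. The moment bound in part (ii) serves only to discard an event of small probability. Part (iii) restricts the costs near zero only. Elsewhere their laws may be irregular or have atoms. The derivative bound is used only to write truncated costs as smooth functions of Gaussian variables. The assumption covers exponential and uniform costs with route-specific scales bounded away from zero and infinity. It also covers gamma and Weibull costs with such scales and a common shape $d$.

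**Stability of nearly optimal plans.** The following result makes the claim below (3.1) precise.

**Theorem 2.** *Under Assumption 1, there is a constant $C$, depending only on $B$ and $d$, such that for $n\ge C$ and $1/n\le\varepsilon\le1$,*
$$
\mathbb ED(\varepsilon)\le(\log n)^C\,n\,\varepsilon^\gamma.
$$

**The classical case.** When the first two moments are known, Theorem 1 becomes explicit.

**Corollary 1.** *Let $A_n$ be the minimum cost of an assignment in an $n\times n$ array of independent exponential variables with mean one. For an absolute constant $C$ and all $n\ge C$,*
$$
d_W\Big(\sqrt n\,(A_n-\zeta(2)),\ \mathcal N\big(0,\,4\zeta(2)-4\zeta(3)\big)\Big)\le(\log n)^C\,n^{-1/90}.
$$

### B Relation to Existing Approaches

Aldous (2001) derives essential uniqueness from a recursive distributional equation on an infinite tree. Cao (2021) derives normality from the decay of correlations for a related recursion. With heterogeneous real margins, the natural recursion involves functions rather than numbers, and under Assumption 1 there need not be a limiting tree at all. We work directly with the finite linear program.

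Several ingredients come from earlier work:

1. Bounding potentials through the expansion of cheap edges (Lemma 1) adapts arguments of Talagrand (1995) and Frieze and Sorkin (2007).
2. The conditional independence of the remaining costs given an optimal basis is due to Karp (1987) and Dyer, Frieze, and McDiarmid (1986).
3. Lemma 4 is a one-variable averaging bound in the spirit of Wegner (1981).
4. Closing many disjoint alternating paths into cycles with additional edges, as in Lemma 5, is a device used for planted matchings by Ding, Wu, Xu, and Yang (2023).

Apart from standard facts, including the Gaussian Poincaré inequality, the proof of Theorem 1 quotes one result. This is the second-order Poincaré inequality of Chatterjee (2009), in the form of Nourdin, Peccati, and Reinert (2009, Theorem 1.1). If $W$ is a $C^2$ function of a standard Gaussian vector, with bounded gradient and Hessian and with variance $\sigma^2>0$, then
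$$
d_W\Big(\frac{W-\mathbb EW}{\sigma},\mathcal N(0,1)\Big)\le\frac{\sqrt{10}}{2\sigma^2}\,\sup\|\nabla W\|\ \sup\|\nabla^2W\|_{\rm op}. \tag{B.1}
$$

### C Proofs

Assumption 1 is in force throughout, and $n$ is large in terms of $B$ and $d$. The letter $C$ denotes a constant depending only on $B$ and $d$, and $K$ denotes a quantity of the form $(\log n)^C$. Both may change from line to line.

By part (i), $n/B\le S\le Bn$ and $n/B^2\le m\le B^2n$, and every feasible plan has entries at most $B$. Let $F_e$ be the distribution function of $c_e$. By part (iii), for $0<y\le n^{1/d}/B$ its density satisfies
$$
\frac{y^{d-1}}{Bn}\le p_e(y)\le\frac{By^{d-1}}n,\qquad|p_e'(y)|\le\frac{B^2p_e(y)}y. \tag{C.1}
$$

Lemmas 1–3 prepare the normal approximation, and Lemmas 4–6 concern the optimal spanning tree. The proofs of the theorems and the corollary then follow. We first show that expensive edges carry almost no mass.

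**Lemma 1.** *Let $q:=6+4/d$. There are a deterministic $K_0\in[1,K]$ and an event $\mathcal E$ with $\mathbb P(\mathcal E^c)\le Cn^{-q}$, on which $\max_ec_e\le n^q$ and the following holds. For every array $c'$ with $0\le c'\le c$ and every $\tau\in[0,1]$, the potentials for $V_\tau(c')$ satisfy*
$$
u_i+v_j\le K_0\quad\text{for all }i,j.
$$
*Consequently, with $K_1:=K_0+3\log N$, every minimizer satisfies $Z_e\le N^{-3/\tau}$ whenever $c'_e\ge K_1$. For $\tau=0$ this bound is read as zero.*

**Proof.** Call an edge *cheap* if $c_e\le\lambda:=(A\log n)^{1/d}$, where $A$ is a large constant. By (C.1), each edge is cheap with probability at least $A\log n/(dBn)$. Let $\Gamma(I)$ be the set of columns joined to the row set $I$ by a cheap edge. Let $\mathcal E$ be the event that $\max_ec_e\le n^q$, that
$$
b(\Gamma(I))\ge\min\{3a(I),\,3S/4\}\quad\text{for all }I, \tag{C.2}
$$
and that (C.2) also holds with rows and columns exchanged.

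Suppose that (C.2) fails for a set $I$ of size $k$. Then $\Gamma(I)$ has at most $3B^2k$ elements, and its complement has at least $n/(4B^2)$. There are at most $N^{(1+3B^2)k}$ choices for these sets. For each choice, the probability that no cheap edge joins $I$ to the complement is at most $\exp\{-kA\log n/(4dB^3)\}$. For large $A$, the sum over $k\ge1$ is at most $n^{-q}$. The same argument applies to columns. Markov's inequality and Assumption 1(ii) handle $\max_ec_e$.

Now work on $\mathcal E$ and put $h:=\lambda+\log B+3\log N$. The description of the potentials in Section 2.1, together with $Z_{ij}\le B$ and $\tau\le1$, gives two facts:

- On a cheap edge, $u_i+v_j\le h$.
- If $u_i+v_j<-h$, then $Z_{ij}\le e^{-h}\le N^{-3}/B$.

Let $R(t):=\{i:u_i\ge t\}$. By the first fact, each column in $\Gamma(R(t))$ has $v_j\le h-t$. By the second, these columns receive total mass at most $1/(BN)$ from rows outside $R(t-2h)$. If $R(t)$ is nonempty, (C.2) therefore gives
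$$
a(R(t-2h))\ge\min\{2a(R(t)),\,2S/3\}.
$$
Start at $t=\max_iu_i$ and iterate $\ell:=\lceil\log_2(BS)\rceil$ times. The rows with $u_i\ge\max u-2h\ell$ then have total supply at least $2S/3$. By symmetry, the columns with $v_j\ge\max v-2h\ell$ have total demand at least $2S/3$. By (C.2), a cheap edge joins these two sets. Hence $\max u+\max v\le(4\ell+1)h=:K_0$. The last claim follows from the form of the minimizer. ∎

The next lemma replaces $V_\tau$ by a regular function of Gaussian variables. Fix a smooth nondecreasing function $\chi$ on $[0,\infty)$ with $\chi(y)=y$ for $y\le K_1$, constant for $y\ge K_1+1$, and with $\chi'\le1$ and $|\chi''|\le C$. Realize $c_e=F_e^{-1}(\Phi(G_e))$ with independent standard normal $G_e$, and put
$$
T_e:=\chi\circ F_e^{-1}\circ\Phi,\qquad\tilde c_e:=T_e(G_e)=\chi(c_e),\qquad W_\tau(G):=V_\tau(\tilde c).
$$
Let $Z^\tau$ be a minimizer for $V_\tau(\tilde c)$.

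**Lemma 2.** *For $\tau,\tau'\in[0,1]$:*

*(a)* $\mathbb E(V_\tau(c)-W_\tau)^2\le C$.

*(b)* $\|\nabla W_\tau\|^2\le Kn$ *almost everywhere. For $\tau>0$, $W_\tau$ is $C^2$ and* $\|\nabla^2W_\tau\|_{\rm op}\le K/\tau$.

*(c)* $\operatorname{Var}(W_\tau-W_{\tau'})\le K\,\mathbb E\|Z^\tau-Z^{\tau'}\|_1$.

**Proof.** (a) Since $\tilde c\le c$, we have $0\le V_\tau(c)-W_\tau\le S\max_ec_e$. The upper bound has fourth moment at most $Cn^q$. By Cauchy–Schwarz, $\mathcal E^c$ contributes at most $C$.

On $\mathcal E$, insert the potentials for $c$ into the dual problem for $\tilde c$. The two arrays differ only where $\tilde c_e\ge K_1$. For $\tau=0$, the potentials remain feasible, so the values agree. For $\tau>0$, (2.2) shows that the values differ by at most $\tau mnN^{-3/\tau}\le1$.

(b) We claim that $T_e$ is $C^2$ with $|T_e'|+|T_e''|\le K$. Write $y(g):=F_e^{-1}(\Phi(g))$. Since $T_e$ is constant where $y\ge K_1+1$, it suffices to consider $y\le K_1+2$. There $\Phi(g)=F_e(y)\le1/2$, so
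$$
\varphi(g)\le(1+|g|)F_e(y),\qquad g^2\le2\log\{1/F_e(y)\}.
$$
By (C.1), $y^d/(Cn)\le F_e(y)\le Cyp_e(y)$. The identities $y'=\varphi(g)/p_e(y)$ and $y''=-gy'-(y')^2p_e'(y)/p_e(y)$ now give
$$
|y'|+|y''|\le Cy(1+g^2)\le Cy(\log n+|\log y|)\le K,
$$
which proves the claim.

The function $W_\tau$ is Lipschitz. It is a minimum of smooth functions indexed by $Z\in\mathcal P$, so its gradient equals $(Z_e^\tau T_e'(G_e))_e$ wherever it exists. Its squared norm is at most $KBS$. For $\tau>0$, the chain rule gives
$$
\nabla^2W_\tau=\operatorname{diag}(T_e')\,\nabla^2V_\tau\,\operatorname{diag}(T_e')+\operatorname{diag}(Z_e^\tau T_e''),
$$
and (2.3) gives the bound.

(c) Apply the Gaussian Poincaré inequality, with the gradient just found and $|Z_e^\tau-Z_e^{\tau'}|\le B$. ∎

**Lemma 3.** *For $\tau\in[0,1]$, the variances of $V_\tau(c)$ and $W_\tau$ both lie between $n/K$ and $Kn$.*

**Proof.** By Lemma 2(a), the two standard deviations differ by at most $C$. The upper bound follows from Lemma 2(b) and the Poincaré inequality.

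For the lower bound, let $Z$ be a minimizer for $V_\tau(c)$, and fix a small constant $y_0>0$. The expected mass that $Z$ puts on edges with $c_e<2y_0$ is at most $Cny_0^d\le S/4$. By Lemma 1, the expected mass on edges with $c_e>K_1$ is at most $C$. Thus
$$
\sum_e\mathbb E\big[Z_e\mathbb 1\{2y_0\le c_e\le K_1\}\big]\ge S/2. \tag{C.3}
$$
Let $\psi_e(y)$ be the value of $V_\tau$ when $c_e$ is replaced by $y$. This function is concave, nondecreasing, and independent of $c_e$. It has supergradient $Z_e$ at $c_e$. Hence $y_0Z_e\le\psi_e(2y_0)-\psi_e(y_0)$ when $c_e\ge2y_0$.

Put $\Delta_e:=\mathbb E[\psi_e(2y_0)-\psi_e(y_0)]$. Since $\mathbb P(c_e\le K_1)\le K/n$, independence and (C.3) give $\sum_e\Delta_e\ge n^2/K$. By monotonicity,
$$
\operatorname{Var}\mathbb E[V_\tau\mid c_e]\ge\mathbb P(c_e\le y_0)\,\mathbb P(c_e\ge2y_0)\,\Delta_e^2\ge\frac{\Delta_e^2}{Cn}.
$$
The centered conditional expectations are projections of $V_\tau$ onto orthogonal subspaces. Therefore
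$$
\operatorname{Var}V_\tau\ge\sum_e\frac{\Delta_e^2}{Cn}\ge\frac{(\sum_e\Delta_e)^2}{Cmn^2}\ge\frac nK.\qquad∎
$$

We turn to stability. The next lemma limits what the planner can gain from independent noise, even when the perturbed edges are chosen after the costs are seen. Here $V_0$ is defined by (2.1) for all real arrays.

**Lemma 4.** *Let $0<w\le1$ and $t>0$. Let $\mathcal M$ be a subset of $\mathcal M_0:=\{e:w\le c_e\le K_0\}$ that depends measurably on $c$. Let the $\omega_e$ be independent uniform signs, independent of $c$. Then*
$$
\mathbb E\big[V_0(c)-V_0(c+t\omega\mathbb 1_{\mathcal M})\big]\le Knt^2/w.
$$

**Proof.** The function $V_0$ is concave. Apply Jensen's inequality to the signs outside $\mathcal M$, given $c$ and the signs in $\mathcal M$. This shows that it suffices to treat $\mathcal M=\mathcal M_0$.

Perturb the entries one at a time. At the step for $e$, the other entries, perturbed or not, are independent of $(c_e,\omega_e)$. Given them, $V_0$ is a concave function $\psi$ of entry $e$, with slopes in $[0,B]$. The expected decrease at this step is
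$$
\int_w^{K_0}\Big\{\psi(y)-\frac{\psi(y+t)+\psi(y-t)}2\Big\}\,p_e(y)\,dy.
$$
The term in braces is nonnegative. Its integral over $\mathbb R$ equals $t^2/2$ times the total mass of $-\psi''$, so it is at most $Bt^2/2$. By (C.1), $p_e\le K/(wn)$ on $[w,K_0]$. Summing over the $mn$ edges proves the lemma. ∎

**The optimal tree.** Call the margins *generic* if $a(I)\ne b(J)$ unless $I$ and $J$ are both empty or both full. Assume for now that they are generic. The support of a vertex of $\mathcal P$ is a forest, and each of its components has equal supply and demand. The support is therefore a spanning tree.

Each such tree $\mathcal T$ determines its vertex $Z^{\mathcal T}$. The costs on $\mathcal T$ determine numbers $(u,v)$ with $u_1=0$ and $u_i+v_j=c_{ij}$ on $\mathcal T$. Define the reduced costs $r_{ij}:=c_{ij}-u_i-v_j$. For every $Z\in\mathcal P$,
$$
\langle c,Z\rangle-\langle c,Z^{\mathcal T}\rangle=\sum_{e\notin\mathcal T}r_eZ_e. \tag{C.4}
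$$
Consider the events
$$
O_{\mathcal T}:=\{u_i+v_j\le K_0\text{ for all }i,j\}\cap\{r_e>0\text{ for all }e\notin\mathcal T\}.
$$
On $O_{\mathcal T}$, the plan $Z^{\mathcal T}$ is the unique optimum, so these events are disjoint.

Their union $O$ contains $\mathcal E$ up to a null set. Indeed, for an optimal vertex, complementary slackness identifies $(u,v)$ with the potentials. Thus $r\ge0$, and Lemma 1 applies. A tie $r_e=0$ with $e\notin\mathcal T$ has probability zero, because $c_e$ is independent of the costs on $\mathcal T$ and has no atom in $[0,K_0]$.

Let $\mathcal G$ record which $O_{\mathcal T}$ occurs, if any, and the costs on that tree. Given $\mathcal G$, on $O_{\mathcal T}$, the costs outside $\mathcal T$ are independent. Each is conditioned only on $c_{ij}>u_i+v_j$, an event of probability at least $1/2$. For $e=(i,j)\notin\mathcal T$ and $0<x\le1$, (C.1) gives
$$
\mathbb P(r_e\le x\mid\mathcal G)\le\frac{Kx^{d_-}}n, \tag{C.5}
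$$
$$
\mathbb P(r_e\le x\mid\mathcal G)\ge\frac{x^{d_+}}{Kn}\quad\text{if }u_i+v_j\ge0. \tag{C.6}
$$

Fix $\rho,w\in(0,1]$ and an integer $k\ge1$. We use three definitions.

- To *push* $\rho$ along a directed walk is to add $\rho$ to each edge traversed from a row to a column, and to subtract $\rho$ from each edge traversed from a column to a row. Pushing along a closed walk preserves the margins.
- A directed path in $\mathcal T$ is *flexible* if $Z_e^{\mathcal T}\ge\rho$ on each edge that it traverses from a column to a row.
- For $\theta\in\mathbb R$, an edge $(i,j)\in\mathcal T$ is *$\theta$-marked* if $c_{ij}\ge w$ and $-v_j\le\theta\le u_i$.

On $O$, let $M$ be the maximum, over $\theta$ and over families of vertex-disjoint flexible paths $P$, of
$$
\sum_P\Big\lfloor\frac{\text{number of $\theta$-marked edges on }P}{3k}\Big\rfloor.
$$
Put $M=0$ outside $O$. The variable $M$ is $\mathcal G$-measurable. The next lemma, which is the central step, shows that long flexible paths are rare.

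**Lemma 5.** *For generic margins and every $0<x\le1$,*
$$
\mathbb EM\le K\Big(1+\frac n{k^2x^{d_+}}+\frac{nx}{\rho wk}\Big).
$$

**Proof.** Choose a maximizing $\theta$ and family of paths as a function of $\mathcal G$. From these paths take $M$ edge-disjoint directed subpaths, called *segments*, each containing exactly $3k$ marked edges. In a segment, call the column endpoints of the first $k$ marked edges its *entries*. Call the next $k$ marked edges its *middle edges*, and the row endpoints of the last $k$ marked edges its *exits*. Following the segment from any entry to any exit traverses all its middle edges.

*Step 1: connections between segments.* Draw an arc from a segment $P$ to a segment $Q$, possibly equal to $P$, if an edge outside $\mathcal T$ with $r_e\le x$ joins an exit of $P$ to an entry of $Q$. Every exit $i$ has $u_i\ge\theta$, and every entry $j$ has $v_j\ge-\theta$. Hence (C.6) applies to all these pairs.

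Suppose that $M\ge800$, and consider two collections of $\lceil M/100\rceil$ segments each. A vertex lies on at most two edges of our paths. The first collection thus has a set $I$ of at least $kM/200\ge4$ exits, and the second has a set $J$ of at least $kM/200$ entries. At most $|I|+|J|\le|I||J|/2$ pairs in $I\times J$ belong to $\mathcal T$. Given $\mathcal G$, the probability that no arc leads from the first collection to the second is therefore at most
$$
\exp\{-k^2M^2x^{d_+}/(Kn)\}.
$$
Let $\mathcal H$ be the event that such an arc exists for every ordered pair of collections. There are at most $4^M$ pairs. So there is a deterministic $M_0$ with
$$
800\le M_0\le K\{1+n/(k^2x^{d_+})\}
$$
such that $\mathbb P(\mathcal H\mid\mathcal G)\ge1/2$ whenever $M\ge M_0$.

*Step 2: the perturbation.* Let $\mathcal M$ be the set of all middle edges when $M\ge M_0$, and the empty set otherwise. A marked edge has $w\le c_{ij}=u_i+v_j\le K_0$, so Lemma 4 applies. Take $t:=4x/\sqrt k$.

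Pushing one unit from an entry to an exit of a segment changes $\langle t\omega\mathbb 1_{\mathcal M},Z\rangle$ by $t$ times a sum of $k$ independent uniform signs. This change does not depend on the chosen entry and exit. Call the segment *favorable* if the change is at most $-t\sqrt k/2=-2x$. The sum of signs has second moment $k$ and fourth moment at most $3k^2$. By the Paley–Zygmund inequality and symmetry, each segment is favorable with probability at least $3/32$, given $c$.

*Step 3: the gain.* Suppose that $M\ge M_0$ and that $\mathcal H$ occurs. From the directed graph on the favorable segments, remove directed cycles one at a time until the remainder is acyclic. Fewer than $2\lceil M/100\rceil$ segments remain. Otherwise, the last and the first $\lceil M/100\rceil$ segments of a topological order would violate $\mathcal H$. The number $M'$ of segments on the removed cycles thus satisfies
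$$
\mathbb E[M'\mid c]\ge3M/32-2\lceil M/100\rceil\ge M/20.
$$
In all other cases put $M'=0$.

Each removed cycle gives a closed walk, which alternates between connecting edges and portions of segments that run from an entry to an exit. Push $\rho$ along all these walks, starting from $Z^{\mathcal T}$. Connecting edges only gain mass. Each tree edge is used at most once, in its flexible direction. The new plan is therefore feasible.

For each segment used, (C.4) shows that the original cost rises by at most $\rho x$, while the perturbation term falls by at least $2\rho x$. Hence, on $O$,
$$
V_0(c+t\omega\mathbb 1_{\mathcal M})\le V_0(c)+\langle t\omega\mathbb 1_{\mathcal M},Z^{\mathcal T}\rangle-\rho xM'.
$$
The inner product has mean zero given $c$. Taking expectations and using Lemma 4 gives
$$
\frac{\rho x}{40}\,\mathbb E\big[M\mathbb 1\{M\ge M_0\}\big]\le\rho x\,\mathbb EM'\le\frac{Knx^2}{wk}.
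$$
Together with the bound on $M_0$, this proves the lemma. ∎

The last lemma is deterministic. It shows that a plan with little mass outside the tree can be far from $Z^{\mathcal T}$ only along flexible paths.

**Lemma 6.** *Let $s$ be an integer with $1\le s<N/2$. Let $Z\in\mathcal P$ and $U:=\sum_{e\notin\mathcal T}Z_e$. There is a family of at most $3N/s$ vertex-disjoint flexible paths, with edge set $\mathcal F$, such that*
$$
\|Z-Z^{\mathcal T}\|_1\le5sU+\rho N+6BN/s+B|\mathcal F|.
$$

**Proof.** Regard $y_e:=Z_e-Z_e^{\mathcal T}$, $e\in\mathcal T$, as a signed flow from rows to columns. Its divergence at a vertex $z$ has absolute value $U_z$, the mass of $Z$ on the edges at $z$ outside $\mathcal T$. We have $\sum_zU_z=2U$ and $|y_e|\le B$.

Deleting a tree edge splits the vertices into two sides. Call the edge *peripheral* if one side has at most $s$ vertices, and *central* otherwise. For a peripheral edge, $|y_e|$ is at most the sum of $U_z$ over its small side. Since $2s<N$, the small sides that contain a given vertex are nested, so there are at most $s$ of them. The peripheral edges therefore contribute at most $2sU$ to $\|y\|_1$.

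The central edges, if any, form a subtree. Each of its leaves has more than $s$ vertices on its side, and these sides are disjoint. The subtree thus has at most $N/s$ leaves. Cutting it at its branch points leaves at most $2N/s$ paths. Cutting further gives at most $3N/s$ pieces, each with at most $s$ edges.

For a piece $P$, let $U_P$ be the sum of $U_z$ over its interior vertices and over all vertices connected to them by peripheral edges. These vertex sets are disjoint, so $\sum_PU_P\le2U$. The flow along $P$, measured in a fixed direction, varies by at most $U_P$.

If this flow is at least $\rho$ throughout $P$, or at most $-\rho$ throughout $P$, then $P$ is flexible in the corresponding direction, because $Z\ge0$. Otherwise $|y_e|\le\rho+U_P$ on $P$. Pieces of the second kind contribute at most $\rho N+2sU$.

Finally, delete the first and last edge of each piece of the first kind. The remaining paths are vertex-disjoint, and we take them as our family. They contribute at most $B|\mathcal F|$, and the deleted edges contribute at most $6BN/s$. The edges outside $\mathcal T$ contribute $U$. ∎

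**Proof of Theorem 2.** First let the margins be generic. Outside $O$ we use $D(\varepsilon)\le2S$, which contributes at most $C$ to the expectation.

On $O_{\mathcal T}$, let $Z\in\mathcal P$ satisfy $\langle c,Z\rangle\le V_0+\varepsilon n$. By (C.4), its mass outside $\mathcal T$ is at most
$$
U^*:=B\,\#\{e\notin\mathcal T:r_e\le\sqrt\varepsilon\}+n\sqrt\varepsilon.
$$
By (C.5), $\mathbb E[U^*\mathbb 1_O]\le Kn\varepsilon^{d_-/2}$.

Let $\mathcal F$ be given by Lemma 6. For $(i,j)\in\mathcal T$, the interval $[-v_j,u_i]$ has length $c_{ij}$. All these intervals lie in one interval of length $K_0$, since $\max u+\max v\le K_0$. Averaging over $\theta$ in that interval, we find a $\theta$ that marks at least a fraction $w/K_0$ of the edges of $\mathcal F$ with $c_e\ge w$. By the definition of $M$, at most $3k(M+3N/s)$ edges of $\mathcal F$ are marked. Hence
$$
|\mathcal F|\le\#\{e:c_e<w\}+\frac{3kK_0}w\Big(M+\frac{3N}s\Big).
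$$
The first term has mean at most $Cnw^d$.

These bounds do not depend on $Z$. The triangle inequality and Lemmas 5 and 6 therefore give
$$
\frac{\mathbb ED(\varepsilon)}n\le K\Big(s\varepsilon^{d_-/2}+\rho+w^d+\frac k{ws}+\frac1{wkx^{d_+}}+\frac x{\rho w^2}\Big), \tag{C.7}
$$
where terms of order $1/n$, $1/s$ and $k/(wn)$ have been absorbed into $k/(ws)$.

Put $\delta:=\varepsilon^\gamma$ and choose
$$
\rho=\delta,\qquad w=\delta^{1/d},\qquad x=\delta^2w^2,\qquad k=\Big\lceil\frac1{\delta wx^{d_+}}\Big\rceil,\qquad s=\Big\lceil\frac k{\delta w}\Big\rceil.
$$
Each of the last five terms in (C.7) is then at most $\delta$. By (3.2),
$$
s\le4x^{-(1+d_+)}=4\delta^{-2(1+1/d)(1+d_+)}=4\delta\,\varepsilon^{-d_-/2}.
$$
So the first term is at most $4\delta$. Also $s\le4\sqrt n<N/2$, as Lemma 6 requires. This proves the theorem for generic margins.

For general margins, we may assume $\varepsilon\le1/2$, since $D\le2S$. Choose generic margins $(a',b')$ with entries in $[1/(2B),2B]$ and total $S$, and a plan $Z'$ with these margins. The margins $(1-\eta)(a,b)+\eta(a',b')$ are generic for all but finitely many $\eta\in(0,1]$. Let $D^\eta$ denote (3.1) for them.

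For fixed $c$, the value of the linear program is continuous in the margins. For small $\eta$, the map $Z\mapsto(1-\eta)Z+\eta Z'$ therefore sends plans within $\varepsilon n$ of the optimum to plans within $2\varepsilon n$ of the new optimum. Thus $D(\varepsilon)\le\liminf_{\eta\to0}D^\eta(2\varepsilon)$. Fatou's lemma and the generic case, with $2B$ in place of $B$, complete the proof. ∎

**Proof of Theorem 1.** The variance bounds are Lemma 3. Put $\tau_0:=n^{-2/5}$ and $\tau':=\max\{\tau,\tau_0\}$. Write $\overline X$ for the standardization of a random variable $X$. By (B.1) and Lemmas 2(b) and 3,
$$
d_W\big(\overline{W_{\tau'}},\mathcal N(0,1)\big)\le\frac K{\tau'\sqrt n}\le Kn^{-1/10}. \tag{C.8}
$$

We claim that
$$
\operatorname{Var}(W_\tau-W_{\tau'})\le Kn\tau_0^\gamma. \tag{C.9}
$$
This is trivial if $\tau\ge\tau_0$, so suppose that $\tau<\tau_0$, and let $\nu\in\{\tau,\tau_0\}$. On $\mathcal P$, the sum $\sum_eZ_e\log Z_e$ lies between $S\log\{S/(mn)\}$ and $S\log B$. Hence
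$$
\langle\tilde c,Z^\nu\rangle\le V_0(\tilde c)+C\tau_0n\log n\le V_0(c)+C\tau_0n\log n.
$$
On $\mathcal E$, Lemma 1 applied to $\tilde c$ gives
$$
\langle c-\tilde c,Z^\nu\rangle\le mn\cdot n^qN^{-3/\tau_0}\le1.
$$
So $\|Z^\tau-Z^{\tau_0}\|_1\le D(C\tau_0\log n)$ on $\mathcal E$. Outside $\mathcal E$, this distance is at most $2S$. Theorem 2 and Lemma 2(c) now give (C.9).

For any two random variables with finite positive variances,
$$
d_W(\overline X,\overline Y)\le\big\{\mathbb E(\overline X-\overline Y)^2\big\}^{1/2}\le2\big\{\operatorname{Var}(X-Y)/\operatorname{Var}X\big\}^{1/2}.
$$
Take $X=V_\tau(c)$ and $Y=W_{\tau'}$. By (C.9) and Lemmas 2(a) and 3, the right side is at most $K\tau_0^{\gamma/2}=Kn^{-\gamma/5}$. Since $\gamma/5<1/10$, combining this with (C.8) proves the theorem. ∎

**Proof of Corollary 1.** By Birkhoff's theorem, $A_n=V_0/n$ for unit margins. Assumption 1 holds with $d=1$, so $\gamma/5=1/90$. Linusson and Wästlund (2004) and Nair, Prabhakar, and Sharma (2005) show that
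$$
\mathbb EA_n=\sum_{k\le n}k^{-2}=\zeta(2)+O(1/n).
$$
Wästlund (2005) shows that $\operatorname{Var}A_n=\{4\zeta(2)-4\zeta(3)\}/n+O(n^{-2})$. Replacing the exact mean and variance in Theorem 1 by their leading terms changes the Wasserstein distance by $O(n^{-1/2})$. ∎
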